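\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}{Condition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}

\title[Almost every $C^{1,\alpha}$ metric]{Geodesic flow and dispersive estimates for almost every $C^{1,\alpha}$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Below $C^{1,1}$ regularity, the geodesics of a Riemannian metric may branch, and the Strichartz and spectral cluster estimates may lose derivatives. We study what happens for almost every $C^s$ metric on a closed manifold, in the sense of prevalence. If $s>(1+\sqrt5)/2$, almost every metric has a Lipschitz geodesic flow and satisfies the same estimates as a smooth metric. The golden ratio is the exact threshold for the first property. For every $1<s<2$, almost every metric loses strictly fewer derivatives than the examples of Smith--Sogge and Smith--Tataru.
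\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regularity $C^{1,1}$ is a threshold both for rays and for waves on a Riemannian manifold. At this regularity the geodesic flow is Lipschitz, and the Strichartz and spectral cluster estimates hold as for smooth metrics \cite{Sm98,Ta01,ST02b,Sm06a}. In every larger H\"older class $C^s$ there are counterexamples. Hartman \cite{Ha50} found metrics with branching geodesics. Smith--Sogge \cite{SS94} and Smith--Tataru \cite{ST02} found metrics that confine waves to tubes too thin for the smooth estimates to hold.

These metrics are carefully adapted to one geodesic, which leaves open whether their behavior is typical. In this paper we add a small random perturbation to an \emph{arbitrary} $C^s$ metric. The perturbation does not remove the roughness of the metric, but it prevents any geodesic from staying aligned with that roughness for long. This brings the threshold from $2$ down to the golden ratio.

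\subsection{Geodesics and dispersive estimates}
Let $M$ be a smooth closed manifold of dimension $d\ge2$, and let $1<s<2$. We write $C^s=C^{1,s-1}$. Let $\mathcal S^s$ be the Banach space of $C^s$ symmetric $2$-tensors on $M$, and $\mathcal M^s\subset\mathcal S^s$ the open cone of metrics. A geodesic is a $C^2$ solution of the geodesic equation. We denote by $\Delta\ge0$ the Laplace--Beltrami operator, and set $\|f\|_{H^\gamma}=\|(1+\Delta)^{\gamma/2}f\|_{L^2}$.

\begin{defi}
A metric has a \emph{Lipschitz geodesic flow} if there are $C,T>0$ such that any two unit speed geodesics satisfy
\[
d_{TM}\big(\dot\gamma(t),\dot{\tilde\gamma}(t)\big)\le C\,d_{TM}\big(\dot\gamma(0),\dot{\tilde\gamma}(0)\big),\qquad 0\le t\le T.
\]
Here $d_{TM}$ is any smooth Riemannian distance on $TM$. In particular, every geodesic is then determined by its initial velocity.
\end{defi}

\begin{defi}
Let $\sigma\ge0$. A metric has \emph{loss at most $\sigma$} if the following estimates hold for $2\le p\le\infty$, $2\le q<\infty$ and $\lambda\ge1$:
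\begin{align}
\|e^{-it\sqrt\Delta}f\|_{L^p([0,1];L^q)}&\lesssim\|f\|_{H^{d/2-d/q-(1-\sigma)/p}}, && \tfrac2p+\tfrac{d-1}q=\tfrac{d-1}2,\label{eq:W}\\
\|e^{-it\Delta}f\|_{L^p([0,1];L^q)}&\lesssim\|f\|_{H^{(1+\sigma)/p}}, && \tfrac2p+\tfrac dq=\tfrac d2,\label{eq:S}\\
\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt\Delta)f\|_{L^{q_d}}&\lesssim\lambda^{(1+\sigma)/q_d}\|f\|_{L^2}, && q_d=\tfrac{2(d+1)}{d-1}.\label{eq:C}
\end{align}
\end{defi}

Smooth metrics have loss $0$. In that case \eqref{eq:S} is due to Burq--G\'erard--Tzvetkov \cite{BGT04} and \eqref{eq:C} to Sogge \cite{So88}. For $C^s$ metrics, Tataru \cite{Ta01} proved \eqref{eq:W}, and Smith \cite{Sm06b} proved \eqref{eq:C}, with
\[
\sigma=\frac{2-s}{2+s}.
\]
By \cite{SS94,ST02}, this value cannot be lowered for all $C^s$ metrics.

\subsection{Description of the random metric}
Fix finitely many charts $\kappa_a:U_a\to(-3,3)^d$ such that the sets $\kappa_a^{-1}((-1,1)^d)$ cover $M$. Fix $\psi\in C^\infty(\R^d)$, positive on $(-1,1)^d$ and zero elsewhere. Let $P_{a,m,\mathbf n}$ be random polynomials on $\R^d$ of degree at most $3$. All their coefficients are independent, with a common even density in $C_c^\infty((-1,1))$. We denote the family of coefficients by $\omega\in[-1,1]^{\mathbf N}$. For $m\ge1$ set
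\begin{equation}\label{eq:bumps}
W_{a,m}(x)=m^{-2}2^{-ms}\sum_{\mathbf n}(\psi P_{a,m,\mathbf n})(2^mx-\mathbf n),
\end{equation}
where $\mathbf n\in\Z^d$ and $2^{-m}\mathbf n\in[-2,2]^d$. The random metric is
\[
g_\omega=\bar g+\varepsilon\mathsf w_\omega,\qquad \mathsf w_\omega=\sum_{a}\sum_{m\ge1}\kappa_a^*\big(W_{a,m}|dx|^2\big).
\]
Since $\|W_{a,m}\|_{C^s}\lesssim m^{-2}$, the law of $\mathsf w_\omega$ has compact support in $\mathcal S^s$. We make only the following assumption.

\begin{assum}\label{as:pos}
One has $\bar g\in\mathcal M^s$, and $\varepsilon>0$ is so small that $g_\omega\in\mathcal M^s$ for every $\omega$.
\end{assum}

\subsection{Main results}
Following Hunt--Sauer--Yorke \cite{HSY92}, a Borel subset of $\mathcal S^s$ is \emph{shy} if some compactly supported probability measure gives measure zero to all its translates. Countable unions of shy sets are shy, and nonempty open sets are not. A property holds for \emph{almost every} $C^s$ metric if it holds on $\mathcal M^s$ outside a shy set. We set
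\[
s_\star=\frac{1+\sqrt5}2,\qquad \sigma_s=\max\Big(0,\frac{1+s-s^2}{2s+1}\Big).
\]

\subsubsection{The geodesic flow} Our first result finds the regularity above which a Lipschitz flow is typical.

\begin{thm}\label{thm:flow}
If $s>s_\star$, almost every $C^s$ metric on $M$ has a Lipschitz geodesic flow. If $s<s_\star$, there is a nonempty open subset of $\mathcal M^s$ in which no metric has a Lipschitz geodesic flow.
\end{thm}

\subsubsection{Dispersive estimates} Our second result covers the whole range $1<s<2$.

\begin{thm}\label{thm:disp}
Almost every $C^s$ metric on $M$ has loss at most $\sigma$ for every $\sigma>\sigma_s$. If $s>s_\star$, almost every $C^s$ metric has loss $0$.
\end{thm}

The positive assertions in both theorems come from the following statement.

\begin{thm}\label{thm:random}
Assume Condition \ref{as:pos}. Almost surely, $g_\omega$ has loss at most $\sigma$ for every $\sigma>\sigma_s$. If $s>s_\star$, then almost surely $g_\omega$ has loss $0$ and a Lipschitz geodesic flow.
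\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item One has $\sigma_s<\frac{2-s}{2+s}$ for all $1<s<2$, because
\[
(2-s)(2s+1)-(1+s-s^2)(2+s)=s^2(s-1).
\]
\item The exceptional set does not depend on the geodesic or on the function $f$. The metric $\bar g$ may be any of the counterexamples above, and $\varepsilon$ may be arbitrarily small.
\item Sogge's $L^\infty$ bound holds for all Lipschitz metrics \cite{Sm06b}. By interpolation, loss $0$ therefore gives his bounds for all $2\le q\le\infty$.
\item We do not claim that $\sigma_s$ is optimal when $s<s_\star$. We also do not decide whether geodesics are typically unique when $s\le s_\star$.
\end{itemize}
\end{rem}

\subsection{Related works}

\subsubsection{Estimates for rough metrics}
Koch--Smith--Tataru \cite{KST} obtained sharp spectral cluster bounds for Lipschitz metrics at exponents larger than $q_d$. Estimates without loss are known below $C^{1,1}$ under structural assumptions, such as bounded curvature \cite{CS19} or a special form of the coefficients \cite{FM26}. Here the metric $\bar g$ has no structure. We use wave packets as in \cite{Sm98,Ta01,KT05}, and the reduction of spectral cluster bounds to an evolution equation as in \cite{Sm06a,KTZ07}.

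\subsubsection{Rough flows and regularization by noise}
Champagnat--Jabin \cite{CJ10} constructed a flow for Newton's equation with an $H^{3/4}$ force, for almost every initial condition. Colombo--Hess-Childs--Rowan \cite{CHR26} proved well-posedness away from the zero set for random velocity fields with H\"older exponent above $1/2$. In their setting the rough oscillations are themselves random and cancel by independence. The oscillations of $\bar g$ are deterministic, so we need another source of cancellation.

Our mechanism is closer to regularization by noise \cite{Da07,CG16,Ge23}, which Galeati--Gubinelli \cite{GG22} formulated in terms of prevalence. There, one random function of time is added to every trajectory. Here the noise is a fixed function of position, and each geodesic selects the part of the noise that it meets. We borrow the averaging identity \eqref{eq:young} from \cite{CG16}. The splitting into a martingale and conditional means is in the spirit of stochastic sewing \cite{Le20}.

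\subsubsection{Perturbations by localized bumps}
Ingremeau--Vogel \cite{IV23} and Moy \cite{Mo26} decorrelate semiclassical phases by integrating by parts in the coefficients of the random bumps met by a trajectory. We use this device in Lemma \ref{lem:mean}.

\subsection{Overview of the proof}
In \S\ref{ss:local} we reduce to a periodic situation. Let $G$ be a positive definite matrix and let $\epsilon_0>0$ be small. A \emph{graded metric} is a sum $g=\sum_{k\ge0}g_k$ of smooth $\Z^d$-periodic symmetric matrix functions such that, with $g_{<k}=\sum_{j<k}g_j$,
\begin{equation}\label{eq:graded}
|\partial^\alpha g_k|\le C_\alpha2^{k(|\alpha|-s)},\qquad |g_{<k}-G|\le\epsilon_0\quad(1\le k\le\infty).
\end{equation}
The partial sums are then bounded in $C^s$. The \emph{periodic model} is the graded metric
\[
g=\bar g+\varepsilon\sum_{m\ge m_0}W_m\,\mathrm{Id}.
\]
Here $\bar g$ is deterministic, periodic and $C^s$, and $W_m$ is the sum \eqref{eq:bumps} over all $\mathbf n\in\Z^d$, with independent polynomials indexed by $\mathbf n$ modulo $2^m$. Let $\bar g=\sum\bar g_k$ be a Littlewood--Paley decomposition. The grading is $g_0=\bar g_{<m_0}$, $g_k=0$ for $0<k<m_0$, and $g_k=\bar g_k+\varepsilon W_k\mathrm{Id}$ for $k\ge m_0$. We assume that \eqref{eq:graded} holds for all values of the coefficients.

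For a curve $\gamma:[0,T]\to\R^d$, define
\[
[f]_{\gamma,T}=\sup_{J,\,y}\Big|\int_Jf(\gamma(t)+y)\,dt\Big|,
\]
where $J$ runs over the subintervals of $[0,T]$ and $y$ over $\R^d$. Let $\delta\in(-1,s-1]$ with $\delta\ne0$, and put $\nu=\max(-\delta,0)$.

\begin{assum}\label{as:X}
There are $c>0$ and constants $C_\alpha$ such that, for all $k\ge1$, all $j\le k$ and every geodesic $\gamma$ of $g_{<k}$ with $|\dot\gamma(0)|=1$,
\[
[\partial^\alpha g_j]_{\gamma,\,c2^{-k\nu}}\le C_\alpha2^{j(|\alpha|-2-\delta)}.
\]
\end{assum}

In other words, after integration along its geodesics the metric behaves as if it were $C^{2+\delta}$. The main step is the following.

\begin{prop}\label{prop:main}
If $\delta<\delta_s:=s+\frac1{s+1}-2$, the periodic model almost surely satisfies Condition \ref{as:X}.
\end{prop}

Note that $\delta_s>0$ exactly when $s>s_\star$. The exponent has a simple meaning. A geodesic is $C^{s+1}$, so it stays within distance $R$ of a parabola for a time $\ell=R^{1/(s+1)}$. A ripple of $\bar g$ with wavelength $R$ can be in phase with the geodesic for that long, and then contributes $R^{s}\ell=R^{2+\delta_s}$ to the integral. We show that the noise prevents anything substantially larger.

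Section \ref{s:dyn} reduces Condition \ref{as:X} to finitely many geodesics at each scale, and deduces the Lipschitz property. Section \ref{s:prob} proves Proposition \ref{prop:main}. Section \ref{s:wave} derives dispersive estimates from Condition \ref{as:X}. The theorems are proved in Sections \ref{s:end} and \ref{s:sharp}.

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$, with $C$ independent of the scales and of $h$. We set $D=-i\partial$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Norms of vectors without a subscript are Euclidean.

\section{Dynamical preliminaries}\label{s:dyn}
In this section $g$ is any graded metric.

\subsection{Integrals along nearby curves}
Let $\gamma$ and $y$ be $C^1$ curves on $[0,T]$. For smooth $f$, put $A(t,y)=\int_{t'}^tf(\gamma(t'')+y)\,dt''$. Differentiating $A(t,y(t))$ gives
\begin{equation}\label{eq:young}
\int_{t'}^tf(\gamma+y)=A(t,y(t))-\int_{t'}^t\nabla_yA(t'',y(t''))\cdot\dot y(t'')\,dt''.
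\end{equation}
Consequently,
\begin{align}
[f]_{\gamma+y,T}&\le[f]_{\gamma,T}+[\nabla f]_{\gamma,T}\|\dot y\|_{L^1},\label{eq:transfer}\\
\Big|\int_0^t\big(f(\gamma+y)-f(\gamma)\big)\Big|&\le[\nabla f]_{\gamma,T}\big(|y(0)|+2\|\dot y\|_{L^1}\big).\label{eq:diff}
\end{align}
Lipschitz weights can be inserted in such integrals, since integration by parts gives
\begin{equation}\label{eq:weight}
\Big|\int_Jw\,u\Big|\le\big(\|w\|_{L^\infty}+\|\dot w\|_{L^1}\big)\sup_{J'\subset J}\Big|\int_{J'}u\Big|.
\end{equation}

\subsection{Stability of geodesics}

\begin{lem}\label{lem:stab}
Let $1\le j\le j'\le\infty$. Let $\gamma$ be a geodesic of $g_{<j}$ and $\gamma+y$ a geodesic of $g_{<j'}$, both defined on $[0,T]$ with initial speed at most $2$. Set
\[
\Theta=1+\sum_{i<j'}[\nabla^2g_i]_{\gamma,T},\qquad e=\sum_{j\le i<j'}\big(\|g_i\|_\infty+[\nabla g_i]_{\gamma,T}\big).
\]
If $\Theta T\le c_1$, then $\sup|\dot y|\le C_1(|\dot y(0)|+\Theta|y(0)|+e)$. The constants $c_1\in(0,1)$ and $C_1$ depend only on \eqref{eq:graded}.
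\end{lem}

\begin{proof}
The geodesic equation has the form $\ddot\gamma=\mathcal A(g(\gamma),\dot\gamma)\nabla g(\gamma)$ with $\mathcal A$ smooth. The function $w=\mathcal A(g_{<j}(\gamma),\dot\gamma)$ is uniformly Lipschitz in $t$, and
\[
\ddot y=w\sum_{i<j'}\big(\nabla g_i(\gamma+y)-\nabla g_i(\gamma)\big)+w\sum_{j\le i<j'}\nabla g_i(\gamma)+O(|y|+|\dot y|+e).
\]
Integrating with the help of \eqref{eq:diff} and \eqref{eq:weight}, we get
\[
\sup|\dot y|\le|\dot y(0)|+Ce+C\Theta\big(|y(0)|+T\sup|\dot y|\big).
\]
The last term is absorbed when $c_1$ is small.
\end{proof}

For $z\in(\R/\Z)^d\times\mathbf S^{d-1}$, let $\gamma_k^z$ be the geodesic of $g_{<k}$ with initial data $z$. Fix $4^{-k}$-dense sets $Z_k$ of initial data, with $\#Z_k\le2^{Ck}$.

\begin{prop}\label{prop:net}
Assume that for some $c_0>0$ and some constants $C_\alpha$,
\begin{equation}\label{eq:net}
[\partial^\alpha g_k]_{\gamma_k^z,\,c_02^{-k\nu}}\le C_\alpha2^{k(|\alpha|-2-\delta)},\qquad k\ge1,\ z\in Z_k.
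\end{equation}
Then Condition \ref{as:X} holds. If $\delta>0$, the metric $g$ has a Lipschitz geodesic flow.
\end{prop}

\begin{proof}
Let $T_k=c2^{-k\nu}$ with $c\le c_0$. We show by induction on $k$ that, for all $z$ and all $i\ge0$,
\begin{equation}\label{eq:ind}
[\nabla^ig_k]_{\gamma_k^z,T_k}\le B_i2^{k(i-2-\delta)},\qquad\int_0^{T_k}|\dot\gamma^z_{k+1}-\dot\gamma^z_k|\le2^{-k}.
\end{equation}
The constants $B_i$ are chosen first, and $c$ afterwards.

Suppose \eqref{eq:ind} holds for smaller indices. By \eqref{eq:transfer},
\begin{equation}\label{eq:ind2}
[\nabla^ig_j]_{\gamma_k^z,T_k}\le(B_i+2B_{i+1})2^{j(i-2-\delta)},\qquad j<k,
\end{equation}
the case $j=0$ being trivial for large $B_i$. Apply Lemma \ref{lem:stab} with $j=j'=k$. We have $\Theta\le B2^{k\nu}$, where $B$ denotes constants that may depend on $B_1,B_2,B_3$ but not on $c$ or $k$. So $\Theta T_k\le c_1$ for small $c$. Hence $\gamma_k^z$ stays within $(1+2C_1)4^{-k}$ of some $\gamma_k^{z'}$ with $z'\in Z_k$. Together with \eqref{eq:net}, this gives
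\[
[\nabla^ig_k]_{\gamma_k^z,T_k}\le C_i'\big(2^{k(i-2-\delta)}+4^{-k}2^{k(i+1-s)}\big),
\]
where $C_i'$ does not depend on the constants $B_i$. Since $\delta\le s-1$, the first part of \eqref{eq:ind} holds if $B_i\ge2C_i'$.

Now apply Lemma \ref{lem:stab} with $j=k$ and $j'=k+1$. Again $\Theta\le B2^{k\nu}$, and $e\le B2^{-k(1+\delta)}$. Therefore $|\dot\gamma^z_{k+1}-\dot\gamma^z_k|\le C_1B2^{-k(1+\delta)}$ on $[0,T_k]$. As $\delta+\nu\ge0$, the second part of \eqref{eq:ind} follows for small $c$. The induction is complete, and \eqref{eq:ind}--\eqref{eq:ind2} give Condition \ref{as:X}.

If $\delta>0$, then $\gamma_k^z$ converges in $C^1([0,c])$ to a geodesic $\gamma^z$ of $g$, and \eqref{eq:ind2} passes to the limit. Lemma \ref{lem:stab} with $j=j'=\infty$ compares $\gamma^z$ with any other geodesic of $g$. This gives uniqueness and the Lipschitz estimate.
\end{proof}

\section{Proof of Proposition \ref{prop:main}: cancellations along geodesics}\label{s:prob}

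We verify \eqref{eq:net} for the periodic model. Fix $k$ large and $z=(x,v)$, and put $R=2^{-k}$ and $n=d-1$. After permuting and reflecting the coordinates, we may assume $v_1\ge|v_i|$ for all $i$. We use $t=x_1$ as a parameter and write points of $\R^d$ as $(t,x')$.

Over an interval $I=[t_0,t_0+2c_2]$ of small deterministic length, $\gamma_k^z$ is a graph $x'=\varphi(t)$ with $|\varphi'|_{\ell^\infty}\le2$. It solves
\begin{equation}\label{eq:graph}
\varphi''=\mathcal B\big(g_{<k}(t,\varphi),\varphi'\big)\nabla g_{<k}(t,\varphi),
\end{equation}
with $\mathcal B$ smooth. Thus $\varphi''$ is bounded in $C^{s-1}$, uniformly in $k$, $z$ and the coefficients. We write
\[
\mathbf j(t)=(\varphi,\varphi',\varphi'')(t)\in\R^{3n},\qquad D_r=\operatorname{diag}(r^{s+1},r^s,r^{s-1}),\qquad \vartheta=\min(1,s^2-s).
\]

Fix a small $\eta>0$, and let $\ell$ be a dyadic number with $\ell^{s+1}$ comparable to $R^{1-\eta}$. Implied constants may depend on $\eta$. In the notation $R^{-C\eta}$, the constant $C$ depends only on $d$.

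The \emph{bump} $(m,\mathbf n)$ has \emph{size} $r=2^{-m}$ and \emph{slab} $[r(\mathbf n_1-1),r(\mathbf n_1+1)]$. We call it \emph{small} if $\ell\le r\le R^\eta$ and its slab lies in $I$. Small bumps occur in $g_{<k}$. Let $\F_t$ be the $\sigma$-algebra generated by all coefficients except those of the small bumps whose slab lies in $[t,\infty)$. The restriction of $\mathbf j$ to $[t_0,t]$ is $\F_t$-measurable.

\subsection{The effect of one bump}

\begin{lem}\label{lem:resp}
Consider a small bump with slab $[t_*,t_*+2r]$ and polynomial $P$, and freeze all other coefficients. Assume that at some time $t_\sharp$ the tangent line to the graph at $t_*$ lies in the cube $r(\mathbf n+[-\frac34,\frac34]^d)$. Then, for $t\in I\cap[t_*,t_*+3r]$,
\[
D_r^{-1}\big(\mathbf j(t;P)-\mathbf j(t;0)\big)=m^{-2}\mathcal L_tP+O(r^\vartheta),
\]
where $\mathcal L_t$ is a uniformly bounded linear map into $\R^{3n}$. The map $\mathcal L_{t_\sharp}$ has a uniformly bounded right inverse. For $t\ge t_\sharp$, so does the first component $\mathcal L_t^0$, which maps into $\R^n$.
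\end{lem}

\begin{proof}
The difference $y=\varphi(\cdot\,;P)-\varphi(\cdot\,;0)$ has zero $2$-jet at $t_*$, so $|y^{(i)}|\lesssim r^{s+1-i}$ for $i\le2$. Subtract the two equations \eqref{eq:graph}. The change in the arguments of $\mathcal B$ contributes $O(r^s)$. The displacement of the point at which the gradient of the frozen metric is evaluated contributes $O(r^{(s+1)(s-1)})$.

In the remaining term, which contains the gradient of the bump, we replace $\mathcal B$ by its value $\mathcal B_*$ at $t_*$, and the graph by its tangent line. This costs $O(r^s)$. In the variables $X=x/r-\mathbf n$, write this line as $(u,\mathsf l(u))$, with $u=t/r-\mathbf n_1$. We obtain
\[
r^{1-s}y''=\varepsilon m^{-2}\mathcal B_*\big(\nabla(\psi P)(u,\mathsf l(u))\otimes\mathrm{Id}\big)+O(r^\vartheta).
\]
Integrating twice gives the expansion and defines $\mathcal L_t$.

Take $P(X)=\mathsf p(X_1)\cdot(X'-\mathsf l(X_1))$, where $\mathsf p$ is an $\R^n$-valued polynomial of degree at most $2$. Let $\mathsf v$ be the slope of the line, let $E$ be the $n\times d$ matrix $(-\mathsf v,\mathrm{Id})$, and put $\Psi(u)=\psi(u,\mathsf l(u))$. Along the line, $\nabla(\psi P)=\Psi E^{\mathsf T}\mathsf p$, which annihilates $(1,\mathsf v)$. The right side of \eqref{eq:graph} at $t_*$ is $-E\,\Gamma((1,\mathsf v),(1,\mathsf v))$, where $\Gamma$ denotes the Christoffel symbols. Their formula gives
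\[
\mathcal B_*\big(\nabla(\psi P)\otimes\mathrm{Id}\big)=\Psi\,\mathcal H\mathsf p,\qquad\mathcal H=\tfrac12(1+|\mathsf v|^2)Eg_*^{-1}E^{\mathsf T},
\]
where $g_*$ is the metric at time $t_*$. The matrix $\mathcal H$ is positive definite.

Let $u_\sharp$ correspond to $t_\sharp$. We have $\Psi\ge0$ and $\Psi(u_\sharp)>0$. If $\mathcal L_{t_\sharp}P=0$, then $\mathsf p(u_\sharp)=0$, so $\mathsf p=(u_\sharp-u)\mathsf p_1$ with $\mathsf p_1$ affine. Moreover $\Psi\mathsf p$ is orthogonal to affine functions on $[-1,u_\sharp]$. Thus $\int_{-1}^{u_\sharp}\Psi\,(u_\sharp-u)|\mathsf p_1|^2du=0$, and $\mathsf p=0$. By counting dimensions, $\mathcal L_{t_\sharp}$ is onto. Constant polynomials $\mathsf p$ show that $\mathcal L^0_t$ is onto for $t\ge t_\sharp$. The bounds are uniform because $g_*$, the rescaled line and the rescaled times range over a compact set.
\end{proof}

In particular, $\mathcal L_{t_\sharp}P$ and $\mathcal L_t^0P$ have smooth compactly supported densities, with uniform bounds.

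\subsection{Anticoncentration of the jet}
Let $\mathcal Q=[-1,1]^{3n}$. Given $\F_{t-2L}$, Taylor's formula places $\mathbf j(t)$ in a known translate of $CD_L\mathcal Q$. The next lemma says that it is spread over this box.

\begin{lem}\label{lem:anti}
Let $L\in[\ell,R^\eta]$ be dyadic, with $[t-2L,t+2L]\subset I$. For every $\mathbf a\in\R^{3n}$,
\[
\mathbf P\big(\mathbf j(t)\in\mathbf a+D_\ell\mathcal Q\ \big|\ \F_{t-2L}\big)\lesssim R^{-\eta}\,\frac{\det D_\ell}{\det D_L}.
\]
\end{lem}

\begin{proof}
Write $\mathbf a=(a_0,a_1,a_2)$, and let $\mathcal E(r,A)$ be the event $\mathbf j(t)\in\mathbf a+AD_r\mathcal Q$. Take dyadic numbers $\ell\le r'\le r\le L$ with $r'\ge r^{1+\vartheta/3}$. Choose the bump of size $r$ with $(t,a_0)\in r(\mathbf n+[-\frac12,\frac12)^d)$. Its polynomial $P$ is independent of $\F_{t-2L}$. Freeze all other coefficients.

Suppose $\mathcal E(r',A)$ occurs for some value of $P$. The tangent line at the beginning of the slab then passes within $O_A(r^2)$ of $(t,a_0)$, so Lemma \ref{lem:resp} applies with $t_\sharp=t$. It shows first that $\mathcal E(r,A+C)$ occurs for every value of $P$. Next, the diagonal entries of $D_r^{-1}D_{r'}$ are at least $r^\vartheta$. Hence $\mathcal E(r',A)$ forces $m^{-2}\mathcal L_tP$ into a fixed translate of $(A+C)D_r^{-1}D_{r'}\mathcal Q$. Since $m\le k$, integration in $P$ gives
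\[
\mathbf P\big(\mathcal E(r',A)\mid\F_{t-2L}\big)\le C_Ak^{6n}\frac{\det D_{r'}}{\det D_r}\,\mathbf P\big(\mathcal E(r,A+C)\mid\F_{t-2L}\big).
\]
Because $R\le\ell\le L\le R^\eta$, one passes from $\ell$ to $L$ in $O_\eta(1)$ such steps.
\end{proof}

\subsection{Mean and variance on short intervals}
Call a function $f$ on $\R^d$ \emph{oscillatory} if for every $N\ge0$ one can write $f=(R^2\Delta_{x'})^Nf_N$ with $|\partial^\beta f_N|\le C_{N,\beta}R^{-|\beta|}$, where $\Delta_{x'}$ is the Euclidean Laplacian. The functions $f^\beta=(R\partial_{x'})^\beta f$ are then oscillatory too. Fix such an $f$. For $i\in\Z$ put
\[
\tau_i=i\ell,\qquad X_i=\int_{\tau_i}^{\tau_{i+1}}f(t,\varphi(t))\,dt.
\]
In the next two lemmas, all the times $\tau_i$ that occur belong to $[t_0,t_0+c_2]$. Note that $|X_i|\lesssim\ell$.

\begin{lem}\label{lem:mean}
One has $|\E[X_i\mid\F_{\tau_{i-2}}]|\lesssim R^{-\eta}\ell^{1+\vartheta}$.
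\end{lem}

\begin{proof}
Choose the bump of size $\ell$ and slab $[\tau_{i-2},\tau_i]$ such that the tangent line at $\tau_{i-2}$ lies in $\ell(\mathbf n+[-\frac12,\frac12)^d)$ at time $\tau_{i-1}$. This choice is $\F_{\tau_{i-2}}$-measurable. Freeze the other coefficients. For $t\in[\tau_i,\tau_{i+1}]$, Lemma \ref{lem:resp} gives
\[
f(t,\varphi(t;P))=f\big(t,\varphi(t;0)+m^{-2}\ell^{s+1}\mathcal L^0_tP\big)+O(\ell^{s+1+\vartheta}/R).
\]
The error is $O(R^{-\eta}\ell^\vartheta)$. We integrate the main term by parts against the density of $\mathcal L_t^0P$. Its mean is $O((k^2R^\eta)^{2N})$ for every $N$.
\end{proof}

\begin{lem}\label{lem:var}
For $j\le i$, one has $\E[X_i^2\mid\F_{\tau_j}]\lesssim R^{-C\eta}\ell^2(1+i-j)^{-s}$.
\end{lem}

\begin{proof}
We may assume $i-j\ge2$. Let $L$ be the largest dyadic number not exceeding $\min((i-j)\ell/2,R^\eta)$. For $\mathbf a\in\R^{3n}$ and an interval $J\subset[\tau_i,\tau_{i+1}]$, set
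\[
\pi_{\mathbf a}(t)=a_0+a_1(t-\tau_i)+\tfrac12a_2(t-\tau_i)^2,\qquad A_Jf(\mathbf a)=\int_Jf(t,\pi_{\mathbf a}(t))\,dt.
\]

\textbf{1.} We claim that the average of $|A_Jf|^2$ over any translate of $CD_L\mathcal Q$ is $O(|J|RL^{-s})$. This is a form of velocity averaging \cite{GLPS88}. Fix $a_2$, and dominate the uniform density in $(a_0,a_1)$ by a smooth function adapted to the same box. Expand the square into an integral over $t,t'\in J$.

The operator $\nabla_{a_1}-(t-\tau_i)\nabla_{a_0}$ annihilates $f(t,\pi_{\mathbf a}(t))$, and acts as $(t'-t)\nabla_{x'}$ on functions of $\pi_{\mathbf a}(t')$. It costs a factor $O(L^{-s})$ when it falls on the density. After two integrations by parts, the average of $f(t,\pi_{\mathbf a}(t))f(t',\pi_{\mathbf a}(t'))$ is
\[
O\Big(\min\Big(1,\frac{R^2}{L^{2s}|t-t'|^2}\Big)\Big).
\]
The claim follows by integration in $t$ and $t'$.

\textbf{2.} Tile $\R^{3n}$ by translates $\mathcal C$ of $D_\ell\mathcal Q$. If $\mathbf j(\tau_i)$ and $\mathbf a$ lie in $\mathcal C$, then $y=\varphi-\pi_{\mathbf a}$ satisfies $\|y\|_{L^\infty}+\|y'\|_{L^1}\le C\ell^{s+1}$ on $[\tau_i,\tau_{i+1}]$. By \eqref{eq:young},
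\[
|X_i|\lesssim R^{-\eta}\sup_{\tau_i\le t\le\tau_{i+1}}\ \sup_{|y|\le C\ell^{s+1}}\ \sum_{|\beta|\le1}\big|A_{[\tau_i,t]}f^\beta(a_0+y,a_1,a_2)\big|.
\]
Split $[\tau_i,t]$ into at most $k$ dyadic intervals of length at least $R$, and a remainder of length at most $R$. Bound the supremum in $y$ by the Sobolev inequality on balls of radius $R$, and then average over $\mathbf a\in\mathcal C$. On the event $\mathbf j(\tau_i)\in\mathcal C$, we obtain
\[
X_i^2\lesssim R^{-C\eta}\Big(R^2+\sum_{|\beta|\le n+1}\sum_J\frac1{|\mathcal C|}\int_{C\mathcal C}|A_Jf^\beta|^2\,d\mathbf a\Big).
\]
Here $C\mathcal C$ is a concentric dilate, and $J$ runs over the dyadic subintervals of $[\tau_i,\tau_{i+1}]$ of length at least $R$. Thus $\sum_J|J|\le k\ell$.

\textbf{3.} Given $\F_{\tau_i-2L}$, the tiles that can contain $\mathbf j(\tau_i)$ lie in one translate of $CD_L\mathcal Q$. We sum over these tiles using Lemma \ref{lem:anti} and Step 1:
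\[
\E[X_i^2\mid\F_{\tau_i-2L}]\lesssim R^{-C\eta}\,\ell RL^{-s}.
\]
The lemma follows because $\tau_j\le\tau_i-2L$, $R\lesssim\ell^{s+1}$ and $L\gtrsim R^\eta(i-j)\ell$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:main}}
Let $J\subset[t_0,t_0+c_2R^\nu]$ be an interval and let $y\in\R^d$. We claim that for every $N$,
\begin{equation}\label{eq:moments}
\Big\|\int_J\partial^\alpha g_k\big((t,\varphi(t))+y\big)dt\Big\|_{L^{2N}(\mathbf P)}\lesssim R^{2+\delta_s-|\alpha|-C\eta}.
\end{equation}

\subsubsection{The random part of $g_k$}
The function $W_k$ is independent of $\varphi$. Given $\varphi$, its contribution is a sum of $O(1/R)$ independent centered terms of size $O(R^{s+1-|\alpha|})$. By Hoeffding's inequality, its norm is $O(R^{s+1/2-|\alpha|})$. This suffices since $\frac12>\frac1{s+1}$.

\subsubsection{The deterministic part of $g_k$}
The function $R^{|\alpha|-s}\partial^\alpha\bar g_k(\cdot+y)$ is bounded, and its frequencies $\zeta$ have size comparable to $1/R$. By a smooth even Fourier cutoff, write it as $f^\parallel+f$, with frequencies in $\{|\zeta'|_{\ell^1}\le|\zeta_1|/4\}$ and $\{|\zeta'|_{\ell^1}\ge|\zeta_1|/8\}$ respectively.

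For $|\mathsf v|_{\ell^\infty}\le2$, apply the multiplier $(i\zeta_1+i\mathsf v\cdot\zeta')^{-1}$ to $f^\parallel$. The resulting function $H(x,\mathsf v)$ satisfies $|H|+|\nabla_{\mathsf v}H|\lesssim R$, and
\[
\frac d{dt}H(t,\varphi,\varphi')=f^\parallel(t,\varphi)+O(R).
\]
So the integral of $f^\parallel$ is $O(R)$.

The function $f$ is oscillatory. Up to $O(\ell)$, its integral is the sum of the $X_i$ with $[\tau_{i-2},\tau_{i+1}]\subset J$. Since $\delta<\delta_s$, we have $\nu\ge(1-\vartheta)/(s+1)$, and hence $|J|\lesssim\ell^{1-\vartheta}$. Lemma \ref{lem:mean} then gives
\[
\sum_i\big|\E[X_i\mid\F_{\tau_{i-2}}]\big|\lesssim R^{-\eta}\ell.
\]
Since $s>1$, Lemma \ref{lem:var} gives $\E[\sum_{i\ge j}X_i^2\mid\F_{\tau_j}]\lesssim R^{-C\eta}\ell^2$ for every $j$. As in Khasminskii's lemma, we expand the $N$th power of $\sum X_i^2$, order the indices, and sum the largest one first. Repeated indices are handled by $X_i^2\lesssim\ell^2$. This yields
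\[
\E\Big[\Big(\sum_iX_i^2\Big)^N\Big]\lesssim\big(R^{-C\eta}\ell^2\big)^N.
\]
In each residue class of $i$ modulo $3$, the variables $X_i-\E[X_i\mid\F_{\tau_{i-2}}]$ are martingale differences. By Burkholder's inequality, $\|\sum X_i\|_{L^{2N}}\lesssim R^{-C\eta}\ell$. This proves \eqref{eq:moments}.

\subsubsection{The union bound}
Choose $\eta$ with $C\eta<\delta_s-\delta$. Restrict $y$ (modulo $\Z^d$) and the endpoints of $J$ to grids of mesh $R^2$. This changes the integral in \eqref{eq:moments} by $O(R^{s+1-|\alpha|})$. The number of triples $(z,J,y)$ with $z\in Z_k$ is then at most a fixed power of $1/R$.

By Markov's inequality with $N$ large and the Borel--Cantelli lemma, almost surely all these integrals are $O_\alpha(R^{2+\delta-|\alpha|})$, for all $k$ and $\alpha$. The derivative of the affine parameter with respect to $t$ is uniformly Lipschitz, so \eqref{eq:weight} gives \eqref{eq:net}. We conclude by Proposition \ref{prop:net}. \qed

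\section{Dispersive estimates for first order equations}\label{s:wave}

In this section $g$ is a deterministic graded metric satisfying Condition \ref{as:X}. We consider an evolution in $t$ of functions of $x\in\R^n$. Either $n=d$ and $g$ depends only on $x$, or $n=d-1$ and $g$ depends on $(t,x)\in\R^d$. Let $F(G',\xi)$ be a smooth real function, defined for $|G'-G|\le\epsilon_0$ and compactly supported in $\xi\in\R^n$. Set
\[
a=F(g,\xi),\qquad a_k=F(g_{<k},\xi).
\]
Let $\Omega\subset\R^n$ be an open ball, and let $j\Omega$ denote its concentric dilates.

\begin{assum}\label{as:F}
A fixed $n'\times n'$ principal block of $\partial_\xi^2F$ is definite for $\xi\in\overline{6\Omega}$. As long as $\xi(t)\in6\Omega$, the Hamiltonian trajectories of $a_k$ project in $\R^d$ to reparametrized geodesics of $g_{<k}$, with speed bounded below.
\end{assum}

We write $a^w$ for the semiclassical Weyl quantization. For symbols with compact support in $\xi$, Schur's test bounds the operator norm on $L^2$ by finitely many $\xi$-derivatives of the symbol. If the symbols are also Lipschitz in $x$, the same test shows that compositions and changes of quantization produce errors $O(h)$.

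\begin{prop}\label{prop:str}
Let $\sigma=0$ if $\delta>0$, and let $\frac{\nu}{s+\nu}<\sigma<1$ if $\delta<0$. Let $p\ge2$ and $2\le q<\infty$ satisfy $\frac2p+\frac{n'}q=\frac{n'}2$. Assume that $u(t)$ has Fourier support in $h^{-1}\Omega$, and that $(hD_t+a^w)u=hf$ on an interval $I$ of length $1$. Then, for small $h$,
\[
\|u\|_{L^p(I;L^q)}\lesssim h^{\frac{1-\sigma}p-n(\frac12-\frac1q)}\big(\|u\|_{L^2(I\times\R^n)}+\|f\|_{L^2(I\times\R^n)}\big).
\]
\end{prop}

\subsection{Setup}
Let $k_1$ be the least integer with $2^{-k_1}\le h^{1/(s+\nu)}$, and put $T=ch^\sigma$ with $c$ small. For $1\le k\le k_1$ we write
\[
R=2^{-k},\qquad T_R=\min(T,R^2/h),\qquad\mathsf e=R^{2+\delta}/h,\qquad b=(a_{k+1}-a_k)/\mathsf e.
\]
Note that $TR^{-\nu}\lesssim c$. For $\mu\in[0,1]$, let $U^\mu(t,t')$ be the unitary propagator of $hD_t+(a^\mu)^w$, where $a^\mu=a_k+\mu b$. We also write $U_k=U^0$, so that $U_{k+1}=U^{\mathsf e}$ whenever $\mathsf e\le1$.

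By \eqref{eq:graded} and $\delta\le s-1$,
\begin{equation}\label{eq:sym}
|\partial_x^\alpha\partial_\xi^\beta a_k|\lesssim R^{1-|\alpha|}\quad(|\alpha|\ge1),\qquad|\partial_x^\alpha\partial_\xi^\beta b|\lesssim hR^{-1-|\alpha|}.
\end{equation}
Let $z(t)=(x(t),\xi(t))$ be a trajectory of $a_k$ with $\xi(t')\in5\Omega$. For $|t-t'|\le T$ we have $\xi(t)\in6\Omega$. Moreover, uniformly in $y\in\R^n$,
\begin{equation}\label{eq:xray}
\Big|\int_{t'}^t\partial_x^\alpha a_k(\cdot,x+y,\xi)\Big|\lesssim R^{2-|\alpha|-\nu}\quad(|\alpha|\ge2),\qquad\Big|\int_{t'}^t\partial_x^\alpha b(\cdot,x+y,\xi)\Big|\lesssim hR^{-|\alpha|},
\end{equation}
where the integrals are along the trajectory and the second bound holds for all $\alpha$. Indeed,
\[
\partial_x^\alpha a_k=w_0\,\partial_x^\alpha g_{<k}+O(R^{2-|\alpha|}),\qquad \partial_x^\alpha(a_{k+1}-a_k)=w_1\,\partial_x^\alpha g_k+O(R^{s+1-|\alpha|}).
\]
The weights $w_0,w_1$ and the speed of the trajectory are uniformly Lipschitz in time. So \eqref{eq:xray} follows from Condition \ref{as:X} and \eqref{eq:weight}.

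Differentiate Hamilton's equations with respect to the initial momentum. The matrices $\mathsf X=\partial x(t)/\partial\xi(t')$ and $\mathsf Y=\partial\xi(t)/\partial\xi(t')$ satisfy
\[
\dot{\mathsf X}=\partial_\xi^2a_k\,\mathsf Y+O(|\mathsf X|),\qquad\dot{\mathsf Y}=-\partial_x^2a_k\,\mathsf X+O(|\mathsf Y|).
\]
Since $\mathsf X(t')=0$, \eqref{eq:weight} and \eqref{eq:xray} give $|\mathsf Y-\mathrm{Id}|\lesssim TR^{-\nu}\sup|\mathsf Y|$. Therefore
\begin{equation}\label{eq:twist}
\frac{\partial x(t)}{\partial\xi(t')}=(t-t')\big(\partial_\xi^2a_k(t',z(t'))+O(c)\big).
\end{equation}

\subsection{Propagation of wave packets}
Let $h\le\tau\le T_R$, and put $\rho=\sqrt{h\tau}\le R$ and $\theta=h/\rho\le1$. For $z=(x,\xi)$, define the unitary operator
\[
\mathcal T_zv(y)=\rho^{-n/2}e^{i\xi\cdot(y-x)/h}v\big((y-x)/\rho\big).
\]
Fix a Schwartz function $\phi$ with $\|\phi\|_{L^2}=1$, whose Fourier transform is supported in the ball centered at $0$ with the radius of $\Omega$.

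\begin{lem}\label{lem:packet}
Let $z(t')\in\R^n\times5\Omega$ and $|t-t'|\le\tau$. Then
\[
U^\mu(t,t')\mathcal T_{z(t')}\phi=e^{iS/h}\,\mathcal T_{z(t)}v,
\]
where $S$ is real and independent of $\mu$. For each $j\ge0$, the function $\partial_\mu^jv$ is bounded in the Schwartz space, uniformly in all parameters.
\end{lem}

\begin{proof}
We have $\mathcal T_{z(t)}^{-1}hD_t\mathcal T_{z(t)}=hD_t+\rho\dot\xi\cdot X-\theta\dot x\cdot D_X-\xi\cdot\dot x$. Take $\dot S=\xi\cdot\dot x-a_k(t,z(t))$ and $S(t')=0$. Then $(hD_t+V+\theta^2K^w)v=0$, where $K^w$ is the Weyl quantization with $h=1$, and
\begin{align*}
V&=a^\mu(x+\rho X,\xi)-a_k(x,\xi)-\rho X\cdot\partial_xa_k(x,\xi),\\
\theta^2K&=a^\mu(x+\rho X,\xi+\theta\Xi)-a^\mu(x+\rho X,\xi)-\theta\Xi\cdot\partial_\xi a_k(x,\xi).
\end{align*}
Write $K=K_0+\mu K_1$. By \eqref{eq:sym} and $\rho/\theta=\tau\le1$, all derivatives of $K_0$ in $(X,\Xi)$ of order at least $1$ are $O(\langle(X,\Xi)\rangle)$. Since $h/(\theta R)\le1$, the same bound holds for $K_1$ and all its derivatives.

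The potential $V$ may be large, and we remove it by a change of gauge. Let
\[
\Lambda=h^{-1}\int_{t'}^tV=\Lambda_0+\mu\Lambda_1.
\]
Then $\nabla\Lambda_0$ vanishes at $X=0$. By \eqref{eq:xray}, the derivatives of $\Lambda_0$ of order at least $2$ are $O(\tau R^{-\nu})=O(1)$, and $\Lambda_1$ is bounded with all its derivatives. Hence $e^{\pm i\Lambda}$ and its $\mu$-derivatives are bounded operators for each norm
\[
\|w\|_N=\sum_{|\alpha|+|\beta|\le N}\|X^\alpha D_X^\beta w\|_{L^2}.
\]
The function $w=e^{i\Lambda}v$ solves $(\tau D_t+\widetilde K)w=0$, with $\widetilde K=e^{i\Lambda}K^we^{-i\Lambda}$ selfadjoint.

An iterated commutator of $\widetilde K$ with the operators $X_j$, $D_j$ is conjugate to an iterated commutator of $K^w$ with $X_j$, $D_j+\partial_j\Lambda$. The symbol of a commutator depends only on the gradients of the two symbols. By the Weyl calculus \cite[Chapter 4]{Zw12}, these commutators have symbols that are $O(\langle(X,\Xi)\rangle)$ with all their derivatives. It follows that
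\[
\|[X^\alpha D_X^\beta,\widetilde K]w\|_{L^2}\lesssim\|w\|_N,\qquad|\alpha|+|\beta|\le N.
\]
The energy estimate and Gronwall's lemma give $\|w(t)\|_N\lesssim1$ for $|t-t'|\le\tau$.

For $j\ge1$, the operator $\partial_\mu^j\widetilde K$ is conjugate to a combination of $K_1^w$ and of iterated commutators of $K^w$ and $K_1^w$ with $\Lambda_1$. It is therefore bounded from $\|\cdot\|_{N+1}$ to $\|\cdot\|_N$. Differentiating the equation, we bound $\partial_\mu^jw$ by induction on $j$.
\end{proof}

For $i=1,2,3$, fix $\chi_i\in C_c^\infty((i+1)\Omega;[0,1])$ equal to $1$ near $\overline{i\Omega}$. We also write $\chi_i$ for $\chi_i(hD)$. Put $\mathsf A=h^{\frac1p-n(\frac12-\frac1q)}$.

\begin{lem}\label{lem:local}
Let $J=[t',t'+T_R]$. Uniformly in $\mu\in[0,1]$ and $t\in J$,
\[
\|\chi_1U^\mu(\cdot,t')\|_{L^2\to L^p(J;L^q)}\lesssim\mathsf A,\qquad\|\partial_\mu^jU^\mu(t,t')\chi_3\|_{L^2\to L^2}\le C_j.
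\]
\end{lem}

\begin{proof}
For $i\le3$, the resolution of the identity by wave packets reads
\[
\chi_iu=(2\pi h)^{-n}\int_{\R^n\times5\Omega}\langle\chi_iu,\mathcal T_z\phi\rangle\,\mathcal T_z\phi\,dz.
\]
Take $\tau=T_R$. By Lemma \ref{lem:packet}, the inner product of $\partial_\mu^jU^\mu\mathcal T_z\phi$ and $\partial_\mu^jU^\mu\mathcal T_{\tilde z}\phi$ decays rapidly in $|x(t)-\tilde x(t)|/\rho+|\xi(t)-\tilde\xi(t)|/\theta$. The flow preserves volume, so the integral of its modulus in either $z$ or $\tilde z$ is $O(h^n)$. Schur's test gives the second bound.

Next let $t,t'$ be any times with $h\le|t-t'|\le T_R$, and take $\tau=|t-t'|$. By Lemma \ref{lem:packet}, the $L^1\to L^\infty$ norm of $\chi_1U^\mu(t,t')\chi_1$ is at most a constant times
\[
\sup_{y,y'}\ (h\rho)^{-n}\int_{\R^n\times5\Omega}\Big\langle\frac{y'-x}\rho\Big\rangle^{-n-1}\Big\langle\frac{y-x(t)}\rho\Big\rangle^{-n-1}dx\,d\xi.
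\]
Suppose two initial points differ only in the $n'$ momentum coordinates of Condition \ref{as:F}. By \eqref{eq:twist} and the convexity of $5\Omega$, they satisfy $|x(t)-\tilde x(t)|\gtrsim\tau|\xi-\tilde\xi|$. The expression above is therefore
\[
O\big(h^{-n}(\rho/\tau)^{n'}\big)=O\big(h^{-n}(h/|t-t'|)^{n'/2}\big).
\]
For $|t-t'|\le h$, this bound follows from Bernstein's inequality. The theorem of Keel--Tao \cite{KT98} turns it, together with unitarity, into the first bound.
\end{proof}

\begin{lem}\label{lem:freq}
For $k\le k_1$, $|t-t'|\le T$ and $i=1,2$, one has $(1-\chi_{i+1})U_k(t,t')\chi_i=O(h^\infty)$ on $L^2$.
\end{lem}

\begin{proof}
Let $N=h^{-(1-1/s)/2}$. Smoothly truncate $a_k$ to $x$-frequencies at most $(Nh)^{-1}$. Since $R\gtrsim h^{1/s}$, this changes the propagator by $O(h^\infty)$. The truncated operator involves only a bounded set of frequencies.

For a unit vector $\mathbf e$, conjugation by $\exp(N\mathbf e\cdot hD)$ replaces $x$ by $x-iNh\mathbf e$ in the symbol. As $a_k$ is Lipschitz, Bernstein's inequality shows that the operator changes by $O(Nh)$. The conjugated propagator thus has norm at most $e^{CNT}$. The support of $1-\chi_{i+1}$ is covered by finitely many half-spaces at a distance $c'>0$ from the support of $\chi_i$. Each contributes $O(e^{-N(c'-CT)})$, which is $O(h^\infty)$ for small $c$.
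\end{proof}

\subsection{Proof of Proposition \ref{prop:str}}
Define
\[
S_k=\mathsf A^{-1}\sup_{t'}\|\chi_1U_k(\cdot,t')\|_{L^2\to L^p([t',t'+T];L^q)}.
\]
Let $k_0$ be the largest $k\le k_1$ with $R^2\ge hT$. Lemma \ref{lem:local} gives $S_{k_0}\lesssim1$. We add the finer scales one at a time.

Let $k_0\le k<k_1$, so that $R^2<4hT$. There is $\eta>0$ such that $TR^\delta\le h^{2\eta}$ for all these $k$ and all small $h$. If $\delta>0$, this is because $R\lesssim h^{1/2}$. If $\delta<0$, it is because $\sigma>\nu/(s+\nu)$. Divide $[t',t'+T]$ at the times $t_i=t'+iT_R$. The number $N_R$ of intervals satisfies
\[
N_R\,\mathsf e\lesssim TR^\delta\le h^{2\eta}.
\]

For $t\in[t_i,t_{i+1}]$, set $\mathcal D_i(t)=U^{\mathsf e}(t,t_i)-U^0(t,t_i)$. By Lemma \ref{lem:local}, $\|\mathcal D_i(t)\chi_3\|_{L^2\to L^2}\lesssim\mathsf e$. To get a similar gain in $L^pL^q$, apply Lagrange interpolation to $\mu\mapsto U^\mu\chi_3$ at the nodes $\mu_j=jh^\eta$, $0\le j\le N$. Evaluating at $\mu=\mathsf e$ and $\mu=0$ gives
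\[
\mathcal D_i(t)\chi_3=\sum_{j=0}^Nc_jU^{\mu_j}(t,t_i)\chi_3+O_{L^2\to L^2}(h^{\eta N}),\qquad\sum_j|c_j|\lesssim\mathsf eh^{-\eta}.
\]
For $N$ large, Lemma \ref{lem:local} and Bernstein's inequality yield
\[
\|\chi_1\mathcal D_i\chi_3\|_{L^2\to L^p([t_i,t_{i+1}];L^q)}\lesssim\mathsf eh^{-\eta}\mathsf A.
\]

Let $v(t)=U_{k+1}(t,t')\chi_2v_0$ with $\|v_0\|_{L^2}=1$. For $t\in[t_i,t_{i+1}]$,
\[
v(t)=U_k(t,t')\chi_2v_0+\sum_{j<i}U_k(t,t_{j+1})\mathcal D_j(t_{j+1})v(t_j)+\mathcal D_i(t)v(t_i).
\]
By Lemma \ref{lem:freq} and its adjoint, we have $\chi_1U_{k+1}(t,t')v_0=\chi_1v(t)$ and $v(t_j)=\chi_3v(t_j)$, up to $O(h^\infty)$. The triangle inequality now gives
\[
S_{k+1}\le(1+CN_R\mathsf e)S_k+CN_R\mathsf eh^{-\eta}\le(1+Ch^{2\eta})S_k+Ch^\eta.
\]
There are $O(|\log h|)$ values of $k$, so $S_{k_1}\lesssim1$.

Finally, $\|a^w-a_{k_1}^w\|\lesssim2^{-k_1s}\lesssim h/T$. Since $u=\chi_1u$, Duhamel's formula bounds the $L^pL^q$ norm of $u$ on each interval of length $T$ by $C\mathsf A(\|u\|_{L^\infty L^2}+\|f\|_{L^1L^2})$. The energy estimate gives $\|u\|_{L^\infty L^2}\le\|u\|_{L^2L^2}+\|f\|_{L^1L^2}$ on $I$. Summing over $O(h^{-\sigma})$ intervals proves the proposition. \qed

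\section{Proof of the almost sure statements}\label{s:end}

\subsection{Reduction to the periodic model}\label{ss:local}
In the charts $\kappa_a$, the values of all the metrics $g_\omega$ on $[-1,1]^d$ lie in a compact set $\mathcal G$ of positive definite matrices. The number $\epsilon_0$ will depend only on $\mathcal G$.

Fix a chart $\kappa_a$, a point $x_0\in(-1,1)^d$ and a large integer $m_0$. Let $g'$ be $g_\omega$ with the terms $W_{a,m}$, $m\ge m_0$, removed. We condition on the coefficients that occur in $g'$, and put $G=g'(x_0)\in\mathcal G$. Let $\beta$ be a cutoff equal to $1$ near $x_0$ and supported in a small ball. Take $G+\beta(g'-G)$, extended periodically, as the deterministic metric of the periodic model. For the random part, extend periodically the bumps of the $W_{a,m}$, $m\ge m_0$, with centers in $x_0+[-\frac12,\frac12)^d$.

If the ball is small and $m_0$ is large, then \eqref{eq:graded} holds, and these choices can be made independently of $\omega$. Thus $M$ is covered by finitely many balls, on each of which $g_\omega$ agrees with a periodic model. Almost surely, all these models satisfy \eqref{eq:net} and Condition \ref{as:X} for all admissible rational $\delta<\delta_s$.

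If $s>s_\star$, we take $\delta>0$ and $\sigma=0$. Proposition \ref{prop:net} then shows that $g_\omega$ has a Lipschitz geodesic flow. If $s\le s_\star$, we have
\[
\frac{-\delta_s}{s-\delta_s}=\frac{1+s-s^2}{2s+1}=\sigma_s.
\]
So Proposition \ref{prop:str} applies with any $\sigma\in(\sigma_s,1)$, once $\delta$ is close to $\delta_s$.

\subsection{End of the proof of Theorem \ref{thm:random}}
Let $\|f\|_{L^2}=1$. Fix a Schwartz function $\beta_0(t)$ with $\beta_0\ge1$ on $[0,1]$ and compactly supported Fourier transform. Let $\xi_0$ be the variable dual to $t$. We treat three cases together:
\[
\begin{array}{lll}
\text{(W)}& u=\beta_0(t)e^{-it\sqrt\Delta}f,& Q=|\xi|_g^2-\xi_0^2,\\[2pt]
\text{(S)}& u=\beta_0(t)e^{-ith\Delta}f,& Q=|\xi|_g^2+\xi_0,\\[2pt]
\text{(C)}& u=f,& Q=|\xi|_g^2-1.
\end{array}
\]
In (W) and (S), $f$ is spectrally localized to $h\sqrt\Delta\in[\frac12,2]$. The semiclassical time frequencies of $u$ then lie in $[-5,-\frac15]$. In (C), $f$ is localized to $\sqrt\Delta\in[h^{-1},h^{-1}+1]$.

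Multiply $u$ by a smooth cutoff supported in one of the balls of \S\ref{ss:local}, and call the result $v$. Let $Q(g,hD)$ be the differential operator with its coefficients on the left, and let $H^2_h$ be the semiclassical Sobolev space. Since $g$ is $C^1$, elliptic regularity gives
\[
\|v\|_{L^2_tH_h^2}\lesssim1,\qquad\|Q(g,hD)v\|_{L^2}\lesssim h,
\]
with no time variable in case (C).

Consider the set $\{Q(G,\cdot)=0\}$, restricted to $\xi_0\in[-5,-\frac15]$ in (W) and (S). It is compact. Cover it by finitely many small balls, and split $v=v_\infty+\sum v_j$ by a corresponding partition of unity in frequency. The commutator of such a multiplier with a Lipschitz function is $O(h)$. Hence every piece satisfies the two bounds above.

\subsubsection{The elliptic part}
On the frequencies of $v_\infty$, we have $|Q(G,\cdot)|\gtrsim\langle\xi\rangle^2$. For small $\epsilon_0$, it follows that $\|v_\infty\|_{L^2_tH^2_h}\lesssim h$. All our exponents satisfy $d(\frac12-\frac1q)\le2$. In (W) and (S), the Sobolev inequality in $x$ and Bernstein's inequality in $t$ give
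\[
\|v_\infty\|_{L^pL^q}\lesssim h^{\frac12+\frac1p-d(\frac12-\frac1q)}.
\]
In (C) we get $\|v_\infty\|_{L^{q_d}}\lesssim h^{1-d/(d+1)}$. These bounds are better than required.

\subsubsection{The characteristic part}
On each small ball we choose $F$ as follows.
\begin{itemize}
\item In (W), take $F=|\xi|_g$, $n=d$ and $n'=d-1$. The block omits a coordinate $\xi_i$ that does not vanish near the ball.
\item In (S), take $F=|\xi|_g^2$ and $n=n'=d$.
\item In (C), relabel the coordinates so that $\partial_{\xi_1}Q\ne0$, and rename $(x_1,\xi_1)$ as $(t,\xi_0)$. Locally the ellipsoid $Q=0$ is a graph $\xi_0=-F(g,\xi')$ with definite Hessian. Here $n=n'=d-1$.
\end{itemize}
Let $\Omega$ be the projection of the ball along $\xi_0$. We take the balls so small that these descriptions hold on $7\Omega$, and we cut off $F$ outside $\overline{6\Omega}$. All these choices, and then that of $\epsilon_0$, can be made uniformly for $G\in\mathcal G$.

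In each case $\xi_0+F$ is locally the product of $Q$ with a smooth nonvanishing function of $g$ and the frequency. Its null bicharacteristics are those of $Q$ up to parametrization, so Condition \ref{as:F} holds. By the composition rule for Lipschitz symbols,
\[
\|(hD_t+a^w)v_j\|_{L^2}\lesssim h,
\]
and Proposition \ref{prop:str} applies.

In (C), we take $p=q=q_d$ and sum over unit intervals in $t$. This gives $\|v_j\|_{L^{q_d}}\lesssim h^{-(1+\sigma)/q_d}$, which proves \eqref{eq:C}. In (W), we obtain \eqref{eq:W} for spectrally localized $f$. In (S), we obtain the bound $h^{-(1+\sigma)/p}$ on each unit interval. Summing over $O(1/h)$ intervals and rescaling time gives \eqref{eq:S} for spectrally localized $f$.

The heat kernel of $\Delta$ satisfies Gaussian bounds, so the multiplier theorem of \cite{DOS02} gives the Littlewood--Paley inequality for $\Delta$ in $L^q$, $2\le q<\infty$. Since $p,q\ge2$, the dyadic estimates can be summed. \qed

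\subsection{Deducing prevalence}
The properties in question define Borel subsets of $\mathcal M^s$. For fixed $C$ and $T$, the Lipschitz estimate fails on a countable union of closed sets, by the Arzel\`a--Ascoli theorem. The estimates \eqref{eq:W}--\eqref{eq:C} can be tested on countably many data and exponents, and the functional calculus of $\Delta$ depends measurably on $g$.

Fix a smooth metric $g_{\rm ref}$. Let $\mathcal N_j$ be the set of metrics $g\ge g_{\rm ref}/j$ for which the conclusion of Theorem \ref{thm:random} fails. Choose $\varepsilon>0$ with $\pm\varepsilon\mathsf w_\omega\le g_{\rm ref}/(3j)$ for all $\omega$, and let $\bar g\in\mathcal S^s$. If $\bar g+\varepsilon\mathsf w_\omega\in\mathcal N_j$ for some $\omega$, then Condition \ref{as:pos} holds. By Theorem \ref{thm:random}, this event has probability zero. Hence each $\mathcal N_j$ is shy, and so is their union. This proves Theorem \ref{thm:disp} and the first part of Theorem \ref{thm:flow}.

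\section{Failure of the Lipschitz property below the golden ratio}\label{s:sharp}

We prove the second part of Theorem \ref{thm:flow}. Let $s<s_\star$, and consider the $C^s$ function $V(u)=\sum_{j\ge0}2^{-js}\sin(2^ju)$. For all $u$ and all small $R$,
\begin{equation}\label{eq:weier}
\sup_{|y|\le R}|V'(u+y)-V'(u)|\gtrsim R^{s-1}.
\end{equation}
To see this, take a Schwartz function $\phi$ whose Fourier transform is supported in $(\frac12,2)$ and does not vanish at $1$. The integral of $V'(u+y)-V'(u)$ against $2^j\phi(2^jy)$ has modulus $c2^{-j(s-1)}$, with $c>0$ independent of $u$ and $j$. For a large constant $A$, the region $|y|\ge A2^{-j}$ contributes at most half of this.

Choose $\bar g\in\mathcal M^s$ equal to $\varrho(x_2)|dx|^2$ on the cube $[-1,1]^d$ of a chart, where $\varrho(u)=1+u^2+\epsilon V(u)$ and $\epsilon>0$ is small. For a metric $g$, put $\Phi_g=-\Gamma_{11}^2$. The map $g\mapsto\Phi_g$ is continuous from $C^s$ to $C^{s-1}$.

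The function $\Phi_{\bar g}=\varrho'/(2\varrho)$ depends only on $x_2$, and has opposite signs at $x_2=\pm\frac12$. By \eqref{eq:weier}, there is $c_3>0$ such that for $|u|\le\frac12$ and small $R$, some $|y|\le R$ satisfies
\begin{equation}\label{eq:osc}
|\Phi_{\bar g}(u+y)-\Phi_{\bar g}(u)|\ge c_3R^{s-1}.
\end{equation}
Let $\mathcal U$ be the open set of metrics $g$ such that $\|\Phi_g-\Phi_{\bar g}\|_{C^{s-1}}<c_3/8$ on the cube and $\Phi_g$ has opposite signs at $\pm\frac12e_2$. It contains $\bar g$.

Suppose that $g\in\mathcal U$ has a Lipschitz geodesic flow. Choose $|u|\le\frac12$ with $\Phi_g(ue_2)=0$, and then $y$ as in \eqref{eq:osc}. Let $\gamma$ and $\tilde\gamma$ be the geodesics that start at $ue_2$ and $(u+y)e_2$ with velocity $e_1$. Their speeds differ by $O(R)$, so the Lipschitz property gives, for small $t$,
\begin{equation}\label{eq:lip}
|\dot{\tilde\gamma}-\dot\gamma|\lesssim R,\qquad\tilde\gamma=\gamma+ye_2+O(Rt).
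\end{equation}
The second coordinate of $\gamma$ satisfies $\dot\gamma_2(0)=\ddot\gamma_2(0)=0$. Hence $\gamma_2(t)=u+O(t^{s+1})$. By the geodesic equation and \eqref{eq:lip},
\[
\ddot{\tilde\gamma}_2-\ddot\gamma_2=\Phi_g(\tilde\gamma)-\Phi_g(\gamma)+O(R+tR^{s-1}).
\]

Let $t\le\tau:=(c_4R)^{1/(s+1)}$. For small $R$ we have $|\tilde\gamma-\gamma|\le2R$, so replacing $\Phi_g$ by $\Phi_{\bar g}$ costs at most $c_3R^{s-1}/4$. Replacing $\gamma_2$ and $\tilde\gamma_2$ by $u$ and $u+y$ then costs $O((c_4R+R\tau)^{s-1})$. Choose $c_4$ small, and then $R$ small. By \eqref{eq:osc}, the function $\ddot{\tilde\gamma}_2-\ddot\gamma_2$ has constant sign on $[0,\tau]$ and modulus at least $c_3R^{s-1}/2$. Therefore
\[
|\dot{\tilde\gamma}(\tau)-\dot\gamma(\tau)|\gtrsim R^{s-1+\frac1{s+1}}=R^{1+\delta_s}.
\]
Since $\delta_s<0$, this contradicts \eqref{eq:lip} as $R\to0$. \qed

\end{document}
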